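\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Kbar}{{\overline K}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Perfect powers with short chains or few digits]
{Perfect powers with short double-base chains\\ or few digits}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A \emph{double-base chain} for an integer is a way of writing it as a sum of
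terms $\pm2^a3^b$, each of which divides the one before it. We show that if a
perfect power $y^d$ has a chain of bounded length, and $y$ has a prime factor
greater than $3$, then $d$ is effectively bounded and $y$ is itself a sum of
boundedly many terms $\pm 2^a3^b$. The same holds for every finite set of primes.

Our methods also apply to ordinary digit expansions. For all $b$ and $k$, we
show that the perfect powers with at most $k$ nonzero digits in base $b$, apart
from those multiplicatively dependent on $b$, come from finitely many
polynomial identities. More generally, we prove the prediction of the
Lang--Vojta conjecture for the points of a finite cover of a torus that lie over
powers of a single number. We also show that only finitely many perfect powers
are sums of two Fibonacci numbers.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite set $\cP$ of primes, and call a nonzero integer a
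\emph{$\cP$-integer} if all of its prime factors lie in $\cP$. The \emph{span}
$s(n)$ of an integer $n$ is the least number of $\cP$-integers whose sum is $n$.
A \emph{chain of length $r$} for $n$ is an expression $n=n_1+\cdots+n_r$ in which
the $n_i$ are $\cP$-integers and each $n_{i+1}$ divides $n_i$. When
$\cP=\{2,3\}$, these are the double-base chains that Dimitrov, Imbert, and
Mishra~\cite{DIM} use for scalar multiplication on elliptic curves.

For $\cP=\{2,3\}$, Dimitrov and Howe~\cite{DH} proved that $s(n)$ is infinitely
often greater than $c\log n/(\log\log n\log\log\log n)$. Their proof counts
residue classes, and so it does not say which integers of a prescribed
arithmetic form have short representations. We take up this question for
perfect powers. If $s(y)$ and $d$ are small, then clearly so is $s(y^d)$. Our
first result is a converse for chains.

\begin{theorem}
\label{T:chains}
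For every $r$ there are constants $C_1$ and $C_2$, depending only on $r$ and
$\cP$, with the following property. If $y>0$ is not a $\cP$-integer, $d\ge2$, and
$y^d$ has a chain of length at most $r$, then $d\le C_1$ and $s(y)\le C_2$. The
constant $C_1$ is effectively computable.
\end{theorem}

An expansion in base $b$ is a special kind of chain, and perfect powers with few
nonzero digits have been studied one number of digits at a time.
Szalay~\cite{Sz} found the squares with three binary digits. Corvaja and
Zannier~\cite{CZ13} and Bennett, Bugeaud, and Mignotte~\cite{BBM1,BBM2} showed
that only finitely many odd perfect powers have four. For five digits, Darsana,
Nair, and Rout~\cite{DNR} recently bounded the prime exponents that can occur,
and binary squares are studied in~\cite{AJKKPS}. As far as we know, all earlier
results for an arbitrary number of digits place restrictions on the gaps between
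the digits; see~\cite{CZ05,Mo,WX}. We need no such restrictions.

\begin{theorem}
\label{T:digits}
Fix $b\ge2$ and $k\ge1$. Consider the numbers $y^d$ with at most $k$ nonzero
digits in base $b$, where $d\ge2$ and where $y$ is a positive integer
multiplicatively independent of $b$.
\begin{enumerate}
\item The exponent $d$ is effectively bounded in terms of $b$ and $k$.
\item There are finitely many identities
\[
P(T)^d=c_1b^{a_1}T^{e_1}+\cdots+c_jb^{a_j}T^{e_j}
\qquad(j\le k,\quad 0<c_i<b),
\]
with $P$ a Laurent polynomial over $\QQ$ in several variables, such that each of
these numbers, together with its expansion, is obtained from one of the
identities by substituting powers of $b$ for the variables.
\item The number $y$ is a sum of a bounded number of terms $\pm b^a$.
\end{enumerate}
\end{theorem}

Statement~(3) is the analog for integers of the conjecture of R\'enyi and
Erd\H{o}s, proved by Schinzel~\cite{Sch}, that a polynomial with a sparse power
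is sparse. The signs are needed: if $x=2^t$ and $y=2+2x-x^2+2x^3+2x^4$, then for
large $t$ the number $y^2$ has eight nonzero binary digits, while $y$ has about $t$.

Statement~(2) is a special case of a theorem about arbitrary polynomial
equations. For $a\in\ZZ^n$ we write
$\gamma^a=(\gamma^{a_1},\ldots,\gamma^{a_n})$.

\begin{theorem}
\label{T:covers}
Let $K$ be a number field, let $\gamma\in K^*$ not be a root of unity, and let
$F\in K[X_1^{\pm1},\ldots,X_n^{\pm1},Y]$ be monic in $Y$. Then the solutions
$(a,y)\in\ZZ^n\times K$ of $F(\gamma^a,y)=0$ form a finite union of sets
\begin{equation}
\label{EQ:family}
\{(a_0+Mt,\ P(\gamma^t)) : t\in\ZZ^m\},
\end{equation}
where $m\ge0$, $a_0\in\ZZ^n$, $M$ is an $n\times m$ integer matrix, and
$P\in K[T_1^{\pm1},\ldots,T_m^{\pm1}]$.
\end{theorem}

In particular, on an irreducible normal finite cover of $\mathbf G_m^n$ that is
ramified, the $K$-rational points over $(\gamma^\ZZ)^n$ are not Zariski dense.
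This is what the Lang--Vojta conjecture predicts. For related results over
function fields, see~\cite{FMZ}.

Our last application concerns Fibonacci numbers. Luca and Patel~\cite{LP} solved
the equation below when $n\equiv m\pmod 2$ and conjectured the full list of
solutions. Finiteness was known under the $abc$ conjecture~\cite{KKLL}.

\begin{theorem}
\label{T:Fib}
The equation $F_n+F_m=y^d$ has only finitely many solutions in integers
$n\ge m\ge0$ and $y,d\ge2$.
\end{theorem}

The difficulty in all of these problems is that the gaps between the terms can
have many different orders of magnitude. To treat a fixed exponent, we add the
terms one order of magnitude at a time and watch the number field that the roots
generate. After collecting some tools in Section~\ref{S:tools}, we show in
Section~\ref{S:stages} that over any number of such steps this field grows as
fast as it can, up to a factor that does not depend on the number of steps. In
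Section~\ref{S:roots} we deduce that unexpected rational roots are rare, because
each one costs a factor of $2$. To bound the exponent, we prove in
Section~\ref{S:logs} an estimate for linear forms in logarithms in which numbers
very close to $1$ contribute no height factor, even when their heights are far
apart. Sections~\ref{S:chains} and~\ref{S:digits} contain the proofs of the four
theorems. Only the bounds on $d$ are effective, and we do not prove
Theorem~\ref{T:chains} for representations that are not chains; see
Remark~\ref{R:open}.

The closest earlier work is that of Corvaja and Zannier. In~\cite{CZ05} they use
the Subspace Theorem to obtain a result like our Theorem~\ref{T:roots}, for all
analytic functions, when there is a single order of magnitude. In~\cite{CZ13}
they handle a second one, for four digits, by Pad\'e approximation. We follow
them in expanding the root as a power series. The use of many solutions of widely
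separated heights goes back to Roth, and our choice of monomials with nearly
constant valuations imitates Vojta's proof of the Mordell conjecture. That
numbers close to $1$ improve Baker's bounds was discovered by Shorey~\cite{Sh},
whose estimate has one measure of closeness for all of the numbers. Our proof in
Section~\ref{S:logs} adapts Laurent's interpolation determinants, as presented
in~\cite{Wa}.

\section{Heights and approximation theorems}
\label{S:tools}

We write $h$ for the absolute logarithmic Weil height. The height of a finite
family $(\alpha_i)$ is that of the point $(1:\alpha_1:\alpha_2:\cdots)$, and the
height of a polynomial is that of its family of coefficients. Absolute values
extend the usual ones on $\QQ$, and a place $w$ of a number field $E$ has
\emph{weight} $[E_w:\QQ_w]/[E:\QQ]$. Liouville's inequality says that for
$\alpha\in E^*$, the weighted sum of $\log|\alpha|_w$ over any set of places is at
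least $-h(\alpha)$.

In Sections~\ref{S:stages} and~\ref{S:roots} we fix a number field $K$, a place
$v$ of $K$, a finitely generated group $\Gamma\subset K^*$, and a number
$\kappa\ge1$. We let $\CC_v$ be the completion of an algebraic closure of $K_v$.
For $x\in\Gamma$ we put $\ell(x)=-\log|x|_v$, and we call $x$ \emph{small} if
\[h(x)\le\kappa\,\ell(x).\]
Products of small elements are small. We fix a finite set $S$ of places of $K$,
containing $v$ and the archimedean places, such that the elements of $\Gamma$ are
$S$-units, and we put $\Log x=(\log|x|_u)_{u\in S}$. Then
$h(x)\le\#S\,\|\Log x\|_\infty$ and $\|\Log x\|_\infty\le[K:\QQ]\,h(x)$.

We often work with an infinite sequence of data and suppress its index. The
symbols $o$, $O$, and $\asymp$ then refer to the limit along the sequence,
inequalities may fail for finitely many terms, and objects that do not vary are
called \emph{fixed}.

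Our first lemma is a form of Eisenstein's theorem.

\begin{lemma}
\label{L:Eis}
Let $G(X_1,\ldots,X_n,Y)$ be a polynomial over a number field $E$, and let
$\theta\in E$ be a simple root of $G(0,Y)$. The power series
$g=\sum c_\nu X^\nu$ with $g(0)=\theta$ and $G(X,g)=0$ has coefficients in $E$,
and the family $(c_\nu)_{|\nu|\le t}$ has height at most $C(t+1)(h(G)+1)$, where
$C$ depends only on $n$ and $\deg G$.
\end{lemma}

\begin{proof}
Dividing by $G_Y(0,\theta)$, we rewrite the equation as
$g-\theta=G^*(X,g-\theta)$, where $G^*$ has no constant term, no term $cY$, and
height $O(h(G)+1)$. By induction, for $\nu\ne0$ the number $c_\nu$ is a universal
polynomial of degree at most $2|\nu|-1$ in the coefficients of $G^*$. The
coefficients of this polynomial are nonnegative integers. Their sum is at most
$\exp(O(|\nu|))$, as we see by setting all coefficients of $G^*$ equal to $1$ and
using the analytic implicit function theorem. The bound follows.
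\end{proof}

We quote three results. The first is Siegel's lemma over a number
field~\cite{BV}.

\begin{theorem}
\label{T:Siegel}
Consider at most $N/2$ homogeneous linear equations in $N$ unknowns over a number
field $E$, whose coefficients form a family of height $H$. There is a solution in
$E^N$, with one coordinate equal to $1$, of height at most $H+\log N+c(E)$.
\end{theorem}

The second is a special case of a theorem of Evertse~\cite[Thm.~1]{Ev84}.

\begin{theorem}
\label{T:Evertse}
For every $n\ge1$ there is an $\epsilon>0$ with the following property. There are
only finitely many projective points $p=(c_0u_0:\cdots:c_nu_n)$, with
$u_i\in\Gamma$ and with nonzero $c_i\in\ZZ$ satisfying
$\log|c_i|\le\epsilon h(p)$, such that $\sum c_iu_i=0$ and no proper subsum
vanishes.
\end{theorem}

The third is Faltings's product theorem~\cite{Fa}. The Corollary in~\cite{Ev95}
places the point $z$ below on a proper product subvariety, and bounds the
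degrees, the heights, and the degree of a field of definition of its factors. We
get our form by taking a hypersurface through a proper factor, by means of its
Chow form, and multiplying by the conjugates.

\begin{theorem}
\label{T:product}
Let $Z_1,\ldots,Z_m$ be blocks of variables, with $m\ge2$, and let $\epsilon>0$.
There is a constant $C$, depending only on $\epsilon$ and the sizes of the blocks,
with the following property. Let $D_1,\ldots,D_m$ be positive integers with
$D_j\ge CD_{j+1}$, and let $\Psi\in\ZZ[Z_1,\ldots,Z_m]$ be nonzero and of degree
at most $D_j$ in $Z_j$. Suppose that $z=(z_1,\ldots,z_m)$ is an algebraic point
such that $\partial^\tau\Psi(z)=0$ whenever $\sum_j|\tau_j|/D_j\le\epsilon$. Then
for some $j$ there is a nonzero $P\in\ZZ[Z_j]$ with
\[P(z_j)=0,\qquad\deg P\le C,\qquad D_j\,h(P)\le C\,(D_1+h(\Psi)).\]
\end{theorem}

\section{Stages}
\label{S:stages}

Fix $\delta\ge1$. A \emph{stage} consists of fixed integers $n,\rho\ge1$, fixed
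vectors $e_1,\ldots,e_n\in\ZZ^\rho$, and a sequence of quadruples $(H,f,x,z)$.
Here $H\to\infty$ is real, $f\in K[X_1,\ldots,X_n,Y]$ has bounded degree and is
monic of degree $\delta$ in $Y$, the point $x\in\Gamma^n$ has small coordinates,
and $z\in\Gamma^\rho$. We require the following.
\begin{enumerate}
\item[(a)] We have $h(f)=o(H)$, and $\ell(x_i)\asymp H$ for all $i$.
\item[(b)] The numbers $\xi_i=x_i/z^{e_i}$ have height $o(H)$, and
$h(z^e)\asymp H$ for every fixed nonzero $e\in\ZZ^\rho$.
\item[(c)] The polynomials $f(0,Y)$ and $f(x,Y)$ are separable, and the $\delta$
roots $\sum c_\nu X^\nu$ of $f$ in $\CC_v[[X]]$ satisfy
$|c_\nu|_v\le C^{|\nu|+1}$ for a fixed $C$.
\end{enumerate}
We write $\xi Z^e$ for the tuple $(\xi_1Z^{e_1},\ldots,\xi_nZ^{e_n})$, and we put
\[G(Z,Y)=f(\xi Z^e,Y)\in K[Z_1^{\pm1},\ldots,Z_\rho^{\pm1},Y],\]
so that $G(z,Y)=f(x,Y)$. The \emph{degree} of the stage is the degree of the
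splitting field of $G$ over $\Kbar(Z)$. The \emph{field} of the stage is the
splitting field of $f(0,Y)f(x,Y)$ over $K$. Both may vary along the sequence.

\begin{proposition}
\label{P:stages}
There is a constant $c$, depending only on $K$, $v$, $\Gamma$, and $\kappa$, with
the following property. Suppose we are given $m\ge2$ stages with
$H_j=o(H_{j+1})$. Let $N_1,\ldots,N_m$ be their degrees and let $E$ be the
compositum of their fields. Then, for all but finitely many terms,
\[N_1\cdots N_m\le c\,[E:K].\]
\end{proposition}

\begin{proof}
Put
\[
A=2[K:\QQ](\#S+2)+4,\qquad A'=[K:\QQ]\kappa A+1,\qquad c=4(2A'+2)^{\#S}.
\]
Suppose that $N=N_1\cdots N_m$ exceeds $c[E:K]$ infinitely often, and keep only
those terms. From now on, implied constants may depend on the stages and on $m$.
Note that $[E:\QQ]$ is bounded. For each term choose $W$ so large that
$H_m=o(W)$ and $c(E)=o(W)$, where $c(E)$ is as in Theorem~\ref{T:Siegel}.

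We give each stage its own variables, and we now let $X$, $Z$, $x$, $z$, $\xi$ stand
for the concatenations of the $m$ blocks. Let $\rho$ be the total number of
variables $Z$. For a multi-index $\mu$ with blocks $\mu_j$, put
$\|\mu\|=\sum_jH_j|\mu_j|$, where $|\cdot|$ is the $\ell^1$-norm. For a monomial
$X^\nu$, put $e(\nu)=\sum\nu_ie_i\in\ZZ^\rho$.

Call $X^\nu$ \emph{light} if $\ell(x^\nu)\le AW$. In that case $\|\nu\|=O(W)$
by~(a), so $\|e(\nu)\|\le C_1W$ for a fixed $C_1$, and $h(\xi^\nu)=o(W)$ by~(b).
Since $x^\nu$ is small, we have $h(x^\nu)\le\kappa AW$. Hence
\begin{equation}
\label{EQ:light}
\|\Log z^{e(\nu)}\|_\infty\le A'W.
\end{equation}

\emph{Step 1: The exponents.}
Let $B(t)=\{\mu\in\ZZ^\rho:\|\mu\|\le tW\}$, and fix $t$ with
$(1+C_1/t)^\rho<2$. Since $W/H_m\to\infty$, we have $\#B(t+C_1)\le2\,\#B(t)$.
Tile $\RR^S$ by half-open cubes of side $W$, and for each cube $Q$ set
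\[
\cA_Q=\{\mu\in B(t):\Log z^\mu\in Q\},\qquad
\cB_Q=\cA_Q+\{e(\nu):X^\nu\text{ is light}\}.
\]
Each $\cB_Q$ lies in $B(t+C_1)$, and by~\eqref{EQ:light} no vector lies in more
than $(2A'+2)^{\#S}$ of these sets. Therefore
$\sum_Q\#\cB_Q\le(c/2)\sum_Q\#\cA_Q$, and some nonempty $\cA_Q$ satisfies
$\#\cB_Q\le(c/2)\#\cA_Q$. Translating both sets by the negative of an element of
$\cA_Q$, we obtain sets $\cA$ and $\cB$ with $\#\cB\le(c/2)\#\cA$ and
\begin{equation}
\label{EQ:thin}
\|\mu\|=O(W),\qquad\|\Log z^\mu\|_\infty\le W\qquad\text{for all }\mu\in\cA.
\end{equation}
In particular, $|\mu|=O(W/H_1)=o(W)$ for $\mu\in\cA$, and $\#\cA\le W^{O(1)}$.

\emph{Step 2: The auxiliary function.}
Write $Z=z(1+T)$, coordinate by coordinate. By~(c), the polynomial $f_j$ has
$\delta$ roots in $E[[X_j]]$, and $G_j(z_j(1+T_j),Y)$ has $\delta$ roots in
$E[[T_j]]$. Let $g$ be the list of all $m\delta$ roots of the first kind and $\eta$
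the list of all roots of the second kind.

For each $j$, choose $N_j$ monomials in the roots of $G_j$, with exponents less
than $\delta$, that are linearly independent over $\Kbar(T_j)$. Their products are
$N$ monomials $M_1(\eta),\ldots,M_N(\eta)$. These are linearly independent over
$\Kbar(T)$, because different stages involve different variables.

For each place $w$ of $E$ above $v$, choose a $K$-embedding $E\subset\CC_v$ that
induces it. On the polydisc $|T_i|\le1/2$, the numbers $x_i(1+T)^{e_i}$ have
absolute value $O(|x_i|_v)$, which tends to $0$. By~(c) we may substitute them into
the series $g$, and this gives all roots of the $G_j$. Thus there is a
reordering $g^w$ of $g$, within each stage, such that
\begin{equation}
\label{EQ:branch}
\eta(T)=g^w\bigl(x(1+T)^e\bigr)\qquad\text{$w$-adically on the polydisc.}
\end{equation}
Let $M_\beta^w\in E[X]$ be the sum of the light terms of the series
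$M_\beta(g^w)$. We look for Laurent polynomials $P_1,\ldots,P_N$ over $E$, with
exponents in $\cA$ and not all zero, such that
\begin{equation}
\label{EQ:system}
\sum_{\beta=1}^NP_\beta(Z)\,M^w_\beta(\xi Z^e)=0\qquad\text{for all }w\mid v.
\end{equation}
This is a system of at most $[E:K]\,\#\cB\le N\,\#\cA/2$ linear equations in
$N\,\#\cA$ unknowns. Light monomials have degree $O(W/H_j)$ in the $j$th block. So
by Lemma~\ref{L:Eis} and conditions~(a) and~(b), the coefficients of the system
form a family of height $\sum_jO(W/H_j)\,o(H_j)+O(\log W)=o(W)$. By
Theorem~\ref{T:Siegel}, there is a solution whose coefficients form a family of
height $o(W)$. Put
\[
\Phi(T)=\sum_{\beta=1}^NP_\beta(z(1+T))\,M_\beta(\eta(T))
=\sum_\tau\Phi_\tau T^\tau.
\]
This is a nonzero element of $E[[T]]$.

\emph{Step 3: Vanishing.}
We claim that for some fixed $\epsilon\in(0,1)$ we have $\Phi_\tau=0$ whenever
$\|\tau\|\le\epsilon W$. The number $\Phi_\tau$ is a sum of $W^{O(1)}$ terms.
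Each is the product of a coefficient of some $P_\beta$, a number $z^\mu$ with
$\mu\in\cA$, a binomial coefficient of size $\exp(o(W))$, and boundedly many
coefficients of the series $\eta$. By~\eqref{EQ:thin}, the family
$(z^\mu)_{\mu\in\cA}$ has height at most $\#S\,W$. After multiplication by a fixed
product of powers of the $1+T_i$, the expression $G_j(z_j(1+T_j),Y)$ becomes a
polynomial of height $O(H_j)$. By Lemma~\ref{L:Eis}, the coefficients of $\eta$
that occur therefore form a family of height $O(\epsilon W)+o(W)$, with an
implied constant independent of $\epsilon$. If $\epsilon$ is small enough, then
\begin{equation}
\label{EQ:height}
h(\Phi_\tau)\le(\#S+1)W.
\end{equation}

Now let $w\mid v$. By~\eqref{EQ:branch} and~\eqref{EQ:system}, only the terms of
$M_\beta(g^w)$ that are not light contribute to $\Phi$. By~(c), on the polydisc
their sum has absolute value at most
\[
\sum_{X^\nu\text{ not light}}C_2^{|\nu|+1}|x^\nu|_v
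\le\exp(-AW/2)\sum_\nu C_2^{|\nu|+1}|x^\nu|_v^{1/2}=O(\exp(-AW/2)),
\]
for a fixed $C_2$. Also $|P_\beta(z(1+T))|_w\le\exp(W+o(W))$ there,
by~\eqref{EQ:thin}. Since $|\tau|=o(W)$, Cauchy's inequality gives
\[\log|\Phi_\tau|_w\le(2-A/2)W=-[K:\QQ](\#S+2)W.\]
The places above $v$ have total weight at least $1/[K:\QQ]$. So
\eqref{EQ:height} and Liouville's inequality force $\Phi_\tau=0$.

\emph{Step 4: The contradiction.}
Permuting the series $\eta$ within each stage gives $(\delta!)^m$ expressions
$\Phi^\pi$, one of which is $\Phi$. Their elementary symmetric functions are
polynomials in the $P_\beta$ and in the coefficients of the $G_j$, with bounded
degree and bounded integer coefficients. The last of these functions that is not
zero is the product of the nonzero $\Phi^\pi$. It is a Laurent polynomial in $Z$
over $E$, of height $o(W)$, whose exponents satisfy $\|\mu\|=O(W)$. Its expansion
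in $T$ is divisible by $\Phi$.

Multiply it by its conjugates over $\QQ$, by a monomial, and by a common
denominator. We obtain a nonzero $\Psi\in\ZZ[Z]$ of height $o(W)$ and of degree at
most $D_j=\lceil C_3W/H_j\rceil$ in the $j$th block, with $C_3$ fixed. By Step~3,
we have $\partial^\tau\Psi(z)=0$ whenever $\sum|\tau_j|/D_j\le\epsilon/(2C_3)$.
Since $D_j/D_{j+1}\to\infty$ and $D_1=o(W)$, Theorem~\ref{T:product} gives an index
$j$ and a nonzero $P\in\ZZ[Z_j]$, of bounded degree and of height $o(H_j)$, with
$P(z_j)=0$.

Pass to a subsequence on which $j$ is fixed, as is the set of monomials in some
minimal vanishing subsum of $P(z_j)$. This subsum has at least two terms, and
by~(b) the projective point that they form has height $\asymp H_j$. This
contradicts Theorem~\ref{T:Evertse}.
\end{proof}

\section{Rational roots}
\label{S:roots}

\begin{theorem}
\label{T:roots}
Let $F\in K[X_1,\ldots,X_n,Y]$ be monic in $Y$, with $F(0,Y)$ separable. Consider
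an infinite sequence of solutions $(x,y)\in\Gamma^n\times K$ of $F(x,y)=0$ in
which every $x_i$ is small and $\ell(x_i)\to\infty$. Then there is a fixed
$R\in K(X)$ such that, for infinitely many terms, $R$ is defined at $x$ and
$y=R(x)$.
\end{theorem}

\begin{proof}
We use induction on $n$. If $n=0$, then $y$ takes finitely many values. Suppose
$n\ge1$, and let $\delta=\deg_YF$.

\emph{Step 1: Cutting a solution into stages.}
Pass to a subsequence on which every ratio $\ell(x_i)/\ell(x_{i'})$ has a limit
in $[0,\infty]$. The coordinates then fall into blocks $x^{(1)},\ldots,x^{(L)}$,
and there are numbers $H_l\to\infty$ with $H_l=o(H_{l+1})$ such that
$\ell(x_i)\asymp H_l$ in the $l$th block. Put
\[f_l(X^{(l)},Y)=F(x^{(1)},\ldots,x^{(l-1)},X^{(l)},0,\ldots,0,Y).\]
Condition~(a) holds because the $x_i$ are small. Condition~(c) holds because $x$
tends to $0$ at $v$, and the roots of $F$ in $\CC_v[[X]]$ converge near $0$ and
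have distinct constant terms.

Pass to a subsequence on which $(\Log x_i)/H_l$ has a limit $\omega_i\in\RR^S$ for
each $i$ in the $l$th block. These limits generate a free abelian group, of rank
$\rho$ say. Choose a basis for it, and write each basis element as an integer
combination of the $\omega_i$. Let $z_1,\ldots,z_\rho$ be the corresponding
monomials in the $x_i$, and let $e_i$ be the coordinate vector of $\omega_i$. Then
condition~(b) holds. We thus have $L$ stages, with polynomials $G_l$ and degrees
$N_l$.

The $v$-coordinate of every $\omega_i$ is negative. Hence for each stage there is
a fixed linear form $\deg\colon\ZZ^\rho\to\ZZ$ that is positive on every $e_i$,
and we use it to grade Laurent polynomials in $Z$. For a field $E$, let $\cR(E)$ be
the domain of formal sums $\sum_{q\ge q_0}P_q$, where $P_q\in E[Z^{\pm1}]$ is
homogeneous of degree $q$. If $g\in E[[X^{(l)}]]$, then $g(\xi Z^e)\in\cR(E)$.

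\emph{Step 2: The tower of fields.}
Let $E_0$ be the splitting field of $F(0,Y)$ over $K$, and let $E_l$ be the
splitting field of $f_l(x^{(l)},Y)$ over $E_{l-1}$. The polynomial $f_l(0,Y)$
splits over $E_{l-1}$, so the roots of $G_l$ lie in $\cR(E_{l-1})$. If elements of
this ring are linearly dependent over $\Kbar(Z)$, then they are dependent over
$E_{l-1}(Z)$, as we see by expanding a relation in a basis of $\Kbar$ over
$E_{l-1}$. Thus the Galois group of $G_l$ over $E_{l-1}(Z)$ has order $N_l$.

Since $G_l$ is monic and $G_l(z,Y)$ is separable, the specialization $Z\mapsto z$
extends to a bijection between the roots of these two polynomials. It identifies
$\Gal(E_l/E_{l-1})$ with a subgroup of the Galois group of $G_l$. So
$[E_l:E_{l-1}]$ divides $N_l$.

We claim that $[E_L:E_{L-1}]=N_L$ for all but finitely many terms. If not, then
$[E_L:E_0]\le N_1\cdots N_L/2$ for infinitely many terms. Fix $q\ge2$ with
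$2^q>c\,\delta!$, where $c$ is the constant of Proposition~\ref{P:stages}. Form a
sequence of $q$-tuples of such terms, going to infinity so quickly that the $H_L$
of each member of the tuple is little-$o$ of the $H_1$ of the next. This gives
$m=qL$ stages to which the proposition applies. The field $E_0$ is common to all
members, so the compositum $E$ satisfies
\[[E:K]\le\delta!\,2^{-q}N_1\cdots N_m<c^{-1}N_1\cdots N_m.\]
This contradiction proves the claim.

\emph{Step 3: Removing the last block.}
The root $y$ of $G_L(z,Y)$ is fixed by $\Gal(E_L/E_{L-1})$. By the claim, the
corresponding root $P$ of $G_L$ lies in $E_{L-1}(Z)$. It is integral over
$E_{L-1}[Z^{\pm1}]$, so it is a Laurent polynomial, and $P(z)=y$. Every conjugate of
$P$ over $K$ is also a root of $G_L$ with value $y$ at $z$. Since $G_L(z,Y)$ is
separable, we conclude that $P\in K[Z^{\pm1}]$.

In $\cR(\Kbar)$ we have $P=g(\xi Z^e)$ for some root $g=\sum c_\nu X^\nu$ of $f_L$.
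Comparing the parts of degree $0$ shows that $\theta=g(0)$ lies in $K$. Since $G_L$
is monic and its exponents lie in a fixed finite set, $P$ has no part of degree
greater than some fixed $q_1$. Therefore
\begin{equation}
\label{EQ:trunc}
y=P(z)=\sum_{\deg e(\nu)\le q_1}c_\nu\,(x^{(L)})^\nu,
\end{equation}
where the sum is over a fixed finite set.

Let $x'=(x^{(1)},\ldots,x^{(L-1)})$. Then $\theta$ is a simple root of
$F(x',0,Y)$. By implicit differentiation, each $c_\nu$ is the value at
$(x',\theta)$ of a fixed rational function over $K$ whose denominator is a power of
$F_Y(X',0,Y)$. By induction, applied to $F(X',0,Y)$, the number $\theta$ is a
fixed rational function of $x'$ for infinitely many terms. Substituting this
into~\eqref{EQ:trunc} completes the proof.
\end{proof}

\section{Logarithms of numbers close to \texorpdfstring{$1$}{1}}
\label{S:logs}

The usual lower bounds for linear forms in logarithms involve the product of the
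heights. In the next theorem, the product is replaced by the maximum.

\begin{theorem}
\label{T:logs}
For all $n\ge0$ and $\Delta\ge1$ there is an effectively computable $C$ with the
following property. Let $\lambda_0,\ldots,\lambda_n\in\CC$ be such that the numbers
$\alpha_i=e^{\lambda_i}$ lie in a number field of degree at most $\Delta$. Let
$b_0,\ldots,b_n$ be integers with $b_0\ne0$ and $|b_i|\le|b_0|$. Let $Q\ge2$,
$U\ge1$, and $a_1,\ldots,a_n\in[1,U]$ satisfy
\[
\log|b_0|\le Q,\quad h(\alpha_0)\le QU,\qquad\text{and}\qquad
h(\alpha_i)\le Qa_i,\quad|\lambda_i|\le Qe^{-a_i}\quad(1\le i\le n).
\]
If $\Lambda=b_0\lambda_0+\cdots+b_n\lambda_n$ is not zero, then
$\log|\Lambda|\ge-Q^CU$.
\end{theorem}

We will use the following case of Philippon's zero
estimate~\cite[Thm.~2.1]{Ph}. Let $\Sigma$ be a finite subset of the group
$\CC^n\times\CC^*$ that contains the identity. Suppose that a nonzero polynomial
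of multidegree at most $(D_1,\ldots,D_n,L)$, where these integers are positive,
vanishes on all sums of $n+1$ elements of $\Sigma$. Then there is a proper
subgroup $V\times G_1$, with $V$ a vector subspace and $G_1$ equal to $\{1\}$ or
$\CC^*$, such that
\begin{equation}
\label{EQ:zero}
\#\bigl(\Sigma\bmod V\times G_1\bigr)\le C(n)\,L\prod_{j\in J}D_j
\end{equation}
for every set $J$ of indices whose standard basis vectors give a basis of
$\CC^n/V$.

\begin{proof}[Proof of Theorem~\ref{T:logs}]
We use induction on $n$. The case $n=0$ is Liouville's inequality. Implied
constants depend only on $n$ and $\Delta$. Replacing $Q$ with a power of
$\lceil Q\rceil$, we may assume that $Q$ is a large integer. Put
\[L=2(Q^2+1)^n,\qquad M=QL(2QL)^n,\qquad H=Q^4LMU,\]
and
\[
D_i=\Bigl\lfloor\frac{H}{Q^2a_i}\Bigr\rfloor,\qquad
S_i=\Bigl\lfloor\frac{D_i}{QL}\Bigr\rfloor\quad(1\le i\le n),\qquad S_0=M.
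\]
Then for $i\ge1$ we have $S_i\ge M$ and $D_i\le2QLS_i$, and $a_iS_i$ lies between
$H/(4Q^3L)$ and $H/(Q^3L)$. Since $H=Q^{O(1)}U$, we may assume that
$|\Lambda|\le e^{-H}$.

\emph{Step 1: A determinant.}
For $s\in\ZZ^{n+1}$, put
\[z_i(s)=s_i-s_0b_i/b_0\quad(1\le i\le n),\qquad
\alpha^s=\alpha_0^{s_0}\cdots\alpha_n^{s_n}.\]
Consider the matrix with entries
\[(\alpha^s)^t\prod_{i=1}^n\binom{b_0z_i(s)}{\tau_i}.\]
Its rows are indexed by the $s$ with $0\le s_i\le(n+1)S_i$. Its $N=L\prod D_i$
columns are indexed by the $(\tau,t)$ with $0\le\tau_i<D_i$ and $0\le t<L$.

We have $|z_i(s)|\le2(n+1)S_i\le D_i$. So the $i$th binomial coefficient is an
integer of absolute value at most $(2e^{Q+1})^{D_i}$, and the product of these
coefficients is at most $e^{O(H/Q)}$. The numbers $(\alpha^s)^t$ form a family of
height $O(LMQU+\sum LS_iQa_i)=O(H/Q)$. Also $\log N=O(H/Q)$. Hence every
$N\times N$ minor has height $O(NH/Q)$.

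On the other hand,
\[(\alpha^s)^t=e^{ts_0\Lambda/b_0}\prod_{i=1}^ne^{t\lambda_iz_i(s)}.\]
The first factor is within $e^{-H/2}$ of $1$. We have
$|t\lambda_iz_i(s)|\le2(n+1)D_ie^{-a_i}$. Therefore, if we replace
$e^{t\lambda_iz_i}$ with the first $Q^2D_i$ terms of its Taylor series, the error
is at most $e^{-a_iQ^2D_i}\le e^{-H/2}$. It follows that each column is the sum of
two columns. The first lists the values at the points $z(s)$ of a polynomial of
degree less than $(Q^2+1)D_i$ in each $z_i$, and its entries are at most
$e^{O(H/Q)}$. The entries of the second are at most $e^{-H/2+O(H/Q)}$.

These polynomials lie in a space of dimension $N/2$. Expanding by columns, we find
that every $N\times N$ minor has absolute value at most $e^{-NH/4+O(NH/Q)}$. As $Q$
is large, Liouville's inequality shows that the matrix has rank less than $N$.

\emph{Step 2: A short relation.}
A dependence among the columns gives a polynomial to which the zero estimate
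applies, with $\Sigma=\{(z(s),\alpha^s):0\le s_i\le S_i\}$. The right side
of~\eqref{EQ:zero} is at most $M\prod_{j\in J}S_j$.

If $V=\CC^n$, then $G_1=\{1\}$ and $\alpha^s$ takes at most $M$ values. Then every
$\alpha_i$ is a root of unity, and so is $e^\Lambda$. Its order is bounded in terms
of $\Delta$, so $|\Lambda|\gg1$, and we are done.

Suppose that $V\ne\CC^n$. Let $u_1,\ldots,u_n$ be the images in $\CC^n/V$ of the
standard basis vectors, and define $u_0$ by $\sum_{i=0}^nb_iu_i=0$. Call
$J\subset\{1,\ldots,n\}$ a \emph{basis} if $(u_j)_{j\in J}$ is a basis of
$\CC^n/V$. For every basis $J$,
\begin{equation}
\label{EQ:few}
\#\Bigl\{\sum_{i=0}^ns_iu_i:0\le s_i\le S_i\Bigr\}\le M\prod_{j\in J}S_j.
\end{equation}
Let $0\le i\le n$ with $i\notin J$. By~\eqref{EQ:few}, the translates of the box
$\{\sum_{j\in J}s_ju_j\}$ by $0,u_i,\ldots,Mu_i$ are not all disjoint. So the
coordinates of $u_i$ in the basis $J$ are rational, with denominators at most $M$.

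Fix a basis $J$ and an index $j\in J$, and let $c_i$ be the $j$-coordinate of $u_i$.
Then $c_j=1$ and $\sum_{i=0}^nb_ic_i=0$. Suppose that $i\ne0,j$ and $c_i\ne0$.
Exchanging $j$ for $i$ gives a basis $J'$ in which the $i$-coordinate of $u_j$ is
$1/c_i$. Hence $|c_i|\le M$. The left side of~\eqref{EQ:few} is at least the
product of the $S_l$ over $J$, and also over $J'$. Thus $1/M\le S_i/S_j\le M$, and
so
\begin{equation}
\label{EQ:scale}
1/(4M)\le a_i/a_j\le4M.
\end{equation}
Finally, $|c_0|\le nM$, because $|b_i|\le|b_0|$.

\emph{Step 3: The induction.}
Let $q\le M^{n+1}$ be a common denominator of the $c_i$. Then
\[q\Lambda=\sum_{i\ne j}b_i\,(q\lambda_i-qc_i\lambda_j)\]
is a linear form in one fewer logarithm. For $i\ne0,j$, replace $a_i$ with
$\min(a_i,a_j)$ if $c_i\ne0$, and leave it alone otherwise. By~\eqref{EQ:scale},
the new form satisfies the hypotheses of the theorem, with the same $U$ and with
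$Q^{O(1)}$ in place of $Q$. The theorem follows by induction.
\end{proof}

We can now bound exponents.

\begin{proposition}
\label{P:exponent}
Let $K$, $v$, $\Gamma$, and $\kappa$ be as in Section~\ref{S:tools}, with $v$
archimedean, and fix $r\ge0$ and a finite set $\mathcal C\subset K$. Suppose that
\[y^d=c_0u_0+\cdots+c_ru_r,\]
where $d\ge1$, $c_i\in\mathcal C$, $u_i\in\Gamma$, and each $u_{i+1}/u_i$ is small.
Suppose also that $y\in K^*$ has no positive power in $\Gamma$. Then $d$ is at most
an effectively computable constant.
\end{proposition}

\begin{proof}
We view $K$ as a subfield of $\CC$ by means of $v$. Implied constants depend only
on the fixed data, and they are effective. We may assume that $d\ge3$, and, after
deleting terms, that no subsum vanishes. Put
\[x_j=u_j/u_0,\qquad A_j=c_0x_0+\cdots+c_jx_j,\qquad a_j=\max(1,\ell(x_j)).\]
Then $1=a_0\le\cdots\le a_r$ and $h(A_j)\ll a_j$. Let $\gamma_1,\ldots,\gamma_s$
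generate $\Gamma$. Multiplying $y$ by an element of $\Gamma$, we may assume that
$y^d=u_0A_r$ with $u_0=\prod\gamma_i^{b_i}$ and $0\le b_i<d$. Thus
$h(y)\ll1+a_r/d$.

We claim that $d\ll a_r$. Indeed, if $a_r\le d$, then $y$ lies in a fixed finite
set. For each such $y$, the logarithmic embedding of $y$ lies outside the real span
of that of $\Gamma$, so $d\ll h(y^d/u_0)=h(A_r)\ll a_r$. It follows that
\begin{equation}
\label{EQ:U0}
U_0:=1+h(y)\ll a_r/d.
\end{equation}

Next we show that $|A_i|\asymp1$ for all $i$. By Liouville's inequality,
$|A_j|\ge e^{-O(a_j)}$. So there is a constant $C'$ such that, if
$a_{j+1}\ge C'a_j$, then $|A_i-A_j|\le|A_j|/2$ for all $i>j$. Up to the first such
$j$, or up to $r$ if there is none, the $a_i$ are bounded. This proves the
assertion.

Let $\mu_0$ be the principal logarithm of $A_0$, and for $i\ge1$ let $\mu_i$ be that
of $A_i/A_{i-1}=1+c_ix_i/A_{i-1}$. Then $|\mu_i|\ll e^{-a_i}$ and
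$h(e^{\mu_i})\ll a_i$. There are a logarithm $\lambda$ of $y$ and an integer $b$,
with $0\le b<d$, such that for every $j<r$ we have
\[
\Lambda_j:=d\lambda-2\pi\sqrt{-1}\,b-\sum_{i=1}^sb_i\log\gamma_i-\sum_{i=0}^j\mu_i
=\sum_{i=j+1}^r\mu_i.
\]
Thus $|\Lambda_j|\ll e^{-a_{j+1}}$, and $\Lambda_j\ne0$ because $A_r\ne A_j$. Apply
Theorem~\ref{T:logs} with $\lambda_0=\lambda$, with $Q\asymp\log d$, and with
$U=\max(U_0,a_j)$, giving the fixed logarithms the parameter $1$. We get
\[a_{j+1}\le(\log d)^{O(1)}\max(U_0,a_j).\]
Hence $a_r\le(\log d)^{O(1)}U_0$. Together with~\eqref{EQ:U0}, this gives
$d\ll(\log d)^{O(1)}$.
\end{proof}

\section{Proof of Theorem~\ref{T:chains}}
\label{S:chains}

Take $K=\QQ$, let $v$ be the real place, let $\Gamma$ be generated by $-1$ and
$\cP$, and let $\kappa=1$. In a chain, $n_{i+1}/n_i$ is the reciprocal of an
integer, so it is small. Proposition~\ref{P:exponent} therefore gives the bound
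on $d$.

Now fix $d$, and suppose that there is a sequence of chains
$y^d=n_1+\cdots+n_r$ of fixed length with $s(y)\to\infty$. We may assume that no
subsum vanishes. After passing to a subsequence, we have $n_1=\xi u^d$ with $\xi$
fixed and $u\in\Gamma$, and each $x_i=n_i/n_1$ is either fixed or tends to $0$. Let
$I$ be the set of indices of the second kind. Then
\[(y/u)^d=\xi\Bigl(c+\sum_{i\in I}x_i\Bigr)\]
for a fixed $c\ne0$. By Theorem~\ref{T:roots}, on a subsequence we have
$y/u=R(x)$, where $R$ is a fixed rational function and $x=(x_i)_{i\in I}$.

By a theorem of Laurent~\cite{La}, the Zariski closure of any subset of $\Gamma^I$
is a finite union of cosets of subtori. So we may assume that the points $x$ are
Zariski dense in one coset. Parametrize it, by an isomorphism, as
$T\mapsto(x_i^*T^{e_i})_{i\in I}$ with $x_i^*\in\Gamma$. The points $x$ then come
from a Zariski dense set of points $t$ with coordinates in $\Gamma$. The
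restriction $P(T)$ of $R$ to the coset satisfies
\[P(T)^d=\xi\Bigl(c+\sum_{i\in I}x_i^*T^{e_i}\Bigr).\]
Therefore $P$ is a fixed Laurent polynomial $\sum p_eT^e$ over $\QQ$.

For each term of the sequence, the Laurent polynomial $(uP(tT))^d$ has integer
coefficients, since they are sums of the $n_i$. The ring $\ZZ[T^{\pm1}]$ is
integrally closed, so every $p_eut^e$ is an integer. An integer of this form is
the product of a $\cP$-integer and the prime-to-$\cP$ part of $p_e$, so it has
bounded span. Hence $y=\sum p_eut^e$ has bounded span, which is a contradiction.
\qed

\begin{remark}
\label{R:open}
We used the chain condition only to know that ratios of terms are small. We do not
know whether Theorem~\ref{T:chains} holds for all representations of length $r$.
A typical sum that escapes our method is $c_0+c_12^a+c_23^b$ with $2^a$ close to
$3^b$, where no term dominates at any place.
\end{remark}

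\section{Proofs of Theorems~\ref{T:digits}, \ref{T:covers}, and~\ref{T:Fib}}
\label{S:digits}

\begin{proof}[Proof of Theorem~\ref{T:covers}]
Let $\Gamma=\gamma^\ZZ$ and choose $v$ with $|\gamma|_v<1$. For a suitable
$\kappa$, all nonnegative powers of $\gamma$ are small. Call a set of the
form~\eqref{EQ:family} a \emph{family} if it consists of solutions. There are
countably many families. If no finite number of them covered the solutions, we
could choose a sequence of solutions whose $j$th term avoids the first $j$
families. So it suffices to show that every infinite sequence of solutions has
infinitely many terms in one family.

We use induction on $n$, the case $n=0$ being clear. If $\langle e,a\rangle$ takes
some value infinitely often for a nonzero $e\in\ZZ^n$, we restrict to a coset of
rank $n-1$ and use the induction hypothesis. So assume that
$|\langle e,a\rangle|\to\infty$ for every $e\ne0$. Then no nonzero Laurent
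polynomial vanishes at $\gamma^a$ for infinitely many terms, because one of its
monomials dominates at $v$.

We may assume that $F$ is squarefree, with discriminant $\Delta\ne0$ in $Y$. Cut
$\RR^n$ into finitely many rational simplicial cones, on each of which the linear
forms $\langle e,\cdot\rangle$ given by the exponents $e$ of $\Delta$ are totally
ordered. Pass to a subsequence on which $a$ lies in one cone, and in one class
modulo the lattice spanned by integer generators of that cone. Then $a=a_0+Mt$,
where the columns of $M$ are the generators and every $t_i\to+\infty$.

Make the corresponding monomial change of variables, and rescale $Y$ by a
monomial. We may then assume that $F\in K[T,Y]$, that the solutions are
$(\gamma^t,y)$, and that $\Delta$ is a monomial times a polynomial $u$ with
$u(0)\ne0$. The Abhyankar--Jung theorem~\cite{PR} says that a monic polynomial with
such a discriminant has all of its roots in
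$\Kbar[[T_1^{1/q},\ldots,T_n^{1/q}]]$ for some $q$. Fixing $t$ modulo $q$ and
changing variables once more, we may assume that the roots $g_1,\ldots,g_\delta$ of
$F$ lie in $\Kbar[[T]]$.

These series are distinct, so there is a differential operator $\partial$ with
constant integer coefficients such that the numbers $(\partial g_i)(0)$ are
distinct. By implicit differentiation, $\partial g_i=A(T,g_i)$ for a single
$A\in K[T,1/\Delta][Y]$. The symmetric functions of the $\partial g_i$ lie in
$K[T,1/\Delta]\cap\Kbar[[T]]=K[T,1/u]$. So for large $N$, the polynomial
\[F^*(T,Y)=\prod_i(Y-u^N\partial g_i)\]
lies in $K[T,Y]$, and $F^*(0,Y)$ is separable. For all but finitely many terms,
the map $Y\mapsto u(\gamma^t)^NA(\gamma^t,Y)$ is a bijection from the $\delta$
distinct roots of $F(\gamma^t,Y)$ to those of $F^*(\gamma^t,Y)$. Let $y^*\in K$ be
the image of $y$.

By Theorem~\ref{T:roots}, there is an $R\in K(T)$ with $y^*=R(\gamma^t)$ for
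infinitely many terms. These points are Zariski dense, so $R=u^N\partial g_i$ for
some $i$. The $\partial g_j$ are distinct, so $g_i$ is fixed by the Galois group of
$F$ over $K(T)$. Since $F$ is monic, $g_i$ is a polynomial $P\in K[T]$. The roots
$y$ and $P(\gamma^t)$ have the same image $y^*$, so $y=P(\gamma^t)$ for infinitely
many terms. These terms lie in one family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:digits}]
Statement~(1) is Proposition~\ref{P:exponent} with $\Gamma=b^\ZZ$ and
$\mathcal C=\{1,\ldots,b-1\}$. For each of the finitely many choices of $d$ and of
the digits $c_1,\ldots,c_j$, apply Theorem~\ref{T:covers} to $Y^d-\sum c_iX_i$ with
$\gamma=b$. The points $b^t$ are Zariski dense, so each family gives an identity.
This proves~(2).

Suppose that $y=P(b^t)$, where $P=\sum p_eT^e$ comes from one of these identities.
Then $P(b^tT)^d$ has integer coefficients, and so does $P(b^tT)$, as in
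Section~\ref{S:chains}. Thus each nonzero term $p_eb^{\langle e,t\rangle}$ is an
integer. If $i$ is the least exponent for which $p_eb^i$ is an integer, then this
term is the fixed integer $p_eb^i$ times a nonnegative power of $b$. This
proves~(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Fib}]
Let $\phi=(1+\sqrt5)/2$, so that $\sqrt5F_n=\phi^n-(-1)^n\phi^{-n}$. No positive
power of $y$ is a unit, so Proposition~\ref{P:exponent} with $\Gamma=\phi^\ZZ$
bounds $d$. Suppose that there are infinitely many solutions with a fixed $d$ and
with fixed parities of $n$ and $m$. By Theorem~\ref{T:covers}, infinitely many lie
in one family. Every infinite subset of $\ZZ_{\ge0}^2$ has two comparable elements.
Applying this to the pairs $(m,n-m)$, we find two solutions $(n,m)$ and
$(n+p,m+q)$ in the family with $p\ge q\ge0$ and $p>0$.

Restricting the family to the line through these two solutions, we see that
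\[f(T)=\alpha T^p+\beta T^q+\beta'T^{-q}+\alpha'T^{-p}\]
is a $d$th power in $\CC[T^{\pm1}]$. Here $\alpha=\phi^n$ and $\beta=\phi^m$, and
$\alpha'$ and $\beta'$ are the negatives of their conjugates, so that
$\alpha\alpha'=\pm1$ and $\beta\beta'=\pm1$. If $p=q$, then $f$ is a binomial and
has simple roots. If $q=0$, then $f$ again has simple roots, because
$5F_m^2\ne\pm4$. So $p>q>0$.

Put $U=1/T$. Then
\[
f/(\alpha T^p)=1+\beta_1U^{p-q}+\beta_2U^{p+q}+\beta_3U^{2p},\qquad
\beta_1\beta_2/\beta_3=\pm1.
\]
The $d$th root with constant term $1$ is a polynomial of degree $2p/d<p+q$. In
degrees less than $p+q$ it agrees with $(1+V)^{1/d}$, where $V=\beta_1U^{p-q}$.
Hence it is a polynomial in $V$, and $p+q=j(p-q)$ for an integer $j$. No coefficient
of the binomial series vanishes, so the root has degree $j-1$ in $V$, and
$d(j-1)=j+1$. The only possibilities are
\[
\Bigl(1+\frac V2-\frac{V^2}8\Bigr)^2=1+V-\frac{V^3}8+\frac{V^4}{64}
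\quad\text{and}\quad
\Bigl(1+\frac V3\Bigr)^3=1+V+\frac{V^2}3+\frac{V^3}{27}.
\]
These give $\beta_1\beta_2/\beta_3=-8$ and $\beta_1\beta_2/\beta_3=9$, and we have a
contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJKKPS} K. Aloui, D. Jamet, H. Kaneko, S. Kopecki, P. Popoli, and
T. Stoll, \emph{On the binary digits of $n$ and $n^2$}, arXiv:2203.05451.

\bibitem{BBM1} M. A. Bennett, Y. Bugeaud, and M. Mignotte, \emph{Perfect powers
with few binary digits and related Diophantine problems}, Ann. Sc. Norm. Super.
Pisa Cl. Sci. (5) \textbf{12} (2013), 941--953.

\bibitem{BBM2} M. A. Bennett, Y. Bugeaud, and M. Mignotte, \emph{Perfect powers
with few binary digits and related Diophantine problems, II}, Math. Proc.
Cambridge Philos. Soc. \textbf{153} (2012), 525--540.

\bibitem{BV} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent. Math.
\textbf{73} (1983), 11--32.

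\bibitem{CZ05} P. Corvaja and U. Zannier, \emph{$S$-unit points on analytic
hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 76--92.

\bibitem{CZ13} P. Corvaja and U. Zannier, \emph{Finiteness of odd perfect powers
with four nonzero binary digits}, Ann. Inst. Fourier \textbf{63} (2013), 715--731.

\bibitem{DNR} Darsana N, P. S. Nair, and S. S. Rout, \emph{Perfect powers with few
digits and $S$-unit coefficients}, arXiv:2610.08310.

\bibitem{DH} V. S. Dimitrov and E. W. Howe, \emph{Lower bounds on the lengths of
double-base representations}, Proc. Amer. Math. Soc. \textbf{139} (2011),
3423--3430.

\bibitem{DIM} V. Dimitrov, L. Imbert, and P. K. Mishra, \emph{Efficient and secure
elliptic curve point multiplication using double-base chains}, ASIACRYPT 2005,
Lecture Notes in Comput. Sci. \textbf{3788}, Springer, 2005, 59--78.

\bibitem{Ev84} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences},
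Compositio Math. \textbf{53} (1984), 225--244.

\bibitem{Ev95} J.-H. Evertse, \emph{An explicit version of Faltings' Product
Theorem and an improvement of Roth's lemma}, Acta Arith. \textbf{73} (1995),
215--248.

\bibitem{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties},
Ann. of Math. (2) \textbf{133} (1991), 549--576.

\bibitem{FMZ} C. Fuchs, V. Mantova, and U. Zannier, \emph{On fewnomials, integral
points, and a toric version of Bertini's theorem}, J. Amer. Math. Soc. \textbf{31}
(2018), 107--134.

\bibitem{KKLL} S. Kebli, O. Kihel, J. Larone, and F. Luca, \emph{On the nonnegative
integer solutions to the equation $F_n\pm F_m=y^a$}, J. Number Theory \textbf{220}
(2021), 107--127.

\bibitem{La} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent.
Math. \textbf{78} (1984), 299--327.

\bibitem{LP} F. Luca and V. Patel, \emph{On perfect powers that are sums of two
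Fibonacci numbers}, J. Number Theory \textbf{189} (2018), 90--96.

\bibitem{Mo} A. Moscariello, \emph{On sparse perfect powers}, arXiv:2101.10415.

\bibitem{PR} A. Parusi\'nski and G. Rond, \emph{The Abhyankar--Jung theorem},
J. Algebra \textbf{365} (2012), 29--41.

\bibitem{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques
commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383; errata and
addenda, ibid. \textbf{115} (1987), 397--398.

\bibitem{Sch} A. Schinzel, \emph{On the number of terms of a power of a
polynomial}, Acta Arith. \textbf{49} (1987), 55--70.

\bibitem{Sh} T. N. Shorey, \emph{Linear forms in the logarithms of algebraic
numbers with small coefficients I, II}, J. Indian Math. Soc. \textbf{38} (1974),
271--292.

\bibitem{Sz} L. Szalay, \emph{The equations $2^n\pm2^m\pm2^l=z^2$}, Indag. Math.
(N.S.) \textbf{13} (2002), 131--142.

\bibitem{Wa} M. Waldschmidt, \emph{Diophantine approximation on linear algebraic
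groups}, Grundlehren Math. Wiss. \textbf{326}, Springer, 2000.

\bibitem{WX} J. T.-Y. Wang and Z. Xiao, \emph{Families of unit equations and
exponential Diophantine problems via integral points}, arXiv:2604.26497.

\end{thebibliography}

\end{document}
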